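\documentclass[11pt,a4paper,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\fock}{\mathcal{F}}
\newcommand{\hfrak}{\mathfrak{H}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\cA}{\mathcal{A}}
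\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\dom}{\operatorname{Dom}}
\newcommand{\ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Renormalization of non-commuting supercritical GSB models]{Coupling constant renormalization of non-commuting spin--boson models with supercritical ultraviolet divergences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We remove the ultraviolet cut-off from a class of generalized spin--boson models with two non-commuting transition matrices and supercritical, Ohmic form factors. The class contains the charged scalar theory of a fixed point source in three space dimensions, which Wilson renormalized in 1970 in a truncated version. Once the bare coupling is fixed by a single renormalization condition, the dressed Hamiltonians converge in the norm resolvent sense, the fields converge with them, and the limit is independent of the shape of the cut-off. The limit is neither Gaussian nor a sum of van Hove models. It is asymptotically free in the inverse coupling: for the charged scalar theory, the bare coupling obeys $g^2\sim4\log\Lambda$. The proof uses no perturbation series. It rests on energy inequalities, a blow-up argument, and a Liouville theorem for observables localized at the source.
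\end{abstract}

\maketitle

\section{Introduction}

A generalized spin--boson (GSB) model~\cite{AH} couples a system with $D$ levels to a Bose field. Its formal Hamiltonian is
\begin{equation}
H^{\rm bare}=K+\dG(\omega)+\sum_{j=1}^N\big(B_j\,a^*(f_j)+B_j^*\,a(f_j)\big),
\end{equation}
where $K,B_j$ are $D\times D$ matrices, $\omega\ge m>0$ is the dispersion relation, and the $f_j$ are form factors. Following Alvarez, Lill, Lonigro and Valent\'in Mart\'in~\cite{ALLV}, we distinguish three degrees of ultraviolet (UV) divergence for $f_j\notin L^2$:
\begin{itemize}
\item \textbf{Case 1}: $\omega^{-1/2}f_j\in L^2$;
\item \textbf{Case 2}: $\omega^{-1/2}f_j\notin L^2$ and $\omega^{-1}f_j\in L^2$;
\item \textbf{Case 3}, the supercritical case: $\omega^{-1}f_j\notin L^2$.
\end{itemize}
This paper treats Case 3 with matrices that do not commute. The basic example is the \emph{charged scalar theory}
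\begin{equation}\label{eq:charged}
H^{\rm bare}=\dG(\omega)+g\big(\sigma_x\,\varphi_1(0)+\sigma_y\,\varphi_2(0)\big),
\end{equation}
where $\varphi_1,\varphi_2$ are relativistic scalar fields of mass $m$ on $\R^3$. The constant $g$ is dimensionless, and the divergences of perturbation theory call for a renormalization of $g$ itself.

\subsection{Previous results}

In Case 1 no counterterm is needed~\cite{Lon}. In Case 2 it is enough to subtract a self-energy, for one normal or $2$-nilpotent matrix~\cite{HLV} and for any number of commuting matrices~\cite{ALLV}. In Case 3, Dam and M{\o}ller~\cite{DM} showed that the standard spin--boson model with fixed parameters becomes trivial. This was extended in~\cite{ALLV}, where the existence of nontrivial Case 3 renormalizations is raised as a question. Falconi, Hinrichs and Valent\'in Mart\'in~\cite{FHV} construct Case 3 Hamiltonians with a single normal transition matrix by a wave function renormalization. They use an explicit dressing transformation, which has no known analogue for~\eqref{eq:charged}.

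The model~\eqref{eq:charged} is much older than this literature. Wentzel~\cite{Wen} studied it at strong coupling. Nickle and Serber~\cite{NS} found that, in the first orders of the expansion in $1/g$, the logarithmic divergences can be absorbed into $g$. Wilson used the model to develop his renormalization group~\cite{W65,W70}. In~\cite{W70} he kept one mode at each of a sequence of momenta with successive ratios above $4\times10^6$, and allowed at most one meson of each charge per mode. He proved that this truncated theory has a renormalized Hamiltonian if the bare coupling is sent to infinity. This is the closest earlier result. To our knowledge, the untruncated theory has not been constructed.

\subsection{Our results (informal)}

We consider rotation invariant GSB models with $N=2$, arbitrary $D$, and any massive bath that is Ohmic at high energy. For these models, which include~\eqref{eq:charged}, we prove the following.
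\begin{itemize}
\item For each cut-off, exactly one bare coupling produces a prescribed large value of the effective coupling at a fixed reference scale (Theorem~\ref{thm:coupling}).
\item With this coupling, the Hamiltonians minus their ground state energies converge in the norm resolvent sense after a unitary dressing. The Weyl operators converge under the same dressing. No subsequence is taken, and the limit does not depend on the cut-off function (Theorem~\ref{thm:conv}).
\item The bare coupling grows like $\sqrt{\log\Lambda}$, with an explicit constant. In the limit, the field near the source is confined to a circle whose radius grows logarithmically with the resolution. This excludes both Gaussian models and van Hove models (Theorem~\ref{thm:AF}).
\end{itemize}

At large coupling the spin aligns with the field. The radial field component then sees a constant source, and the tangential component sees a source that moves freely. This Gaussian picture has no preferred scale, and we show that it persists from each scale to the next. We then show that, in the Gaussian limit, a symmetric observable localized at the source is a constant plus a multiple of one particular field, provided that it grows slowly enough with the energy. It follows that a change of the cut-off can be compensated by a change of the coupling, up to a negative power of $\Lambda$.

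Several ideas are borrowed. The iteration over scales is Wilson's, and the use of Hamiltonians with an infrared cut-off goes back to~\cite{Fro,Piz}. Deriving a decay estimate from a blow-up and a Liouville theorem follows Simon's proof of the Schauder estimates~\cite{Sim}. Describing point fields by energy bounds is due to Fredenhagen and Hertel~\cite{FH}. Our dressing removes matrix elements far from the energy diagonal, as in~\cite{GW}.

\subsection{The model in physics}

Besides meson theory, \eqref{eq:charged} describes a qubit coupled to two competing Ohmic baths~\cite{CN}. At strong coupling it is expected to be equivalent to the dissipative rotor of Ambegaokar, Eckern and Sch\"on~\cite{AES}, or circular brane model~\cite{LZ}. This is a boundary sigma model with coupling $g_0=2/g^2$. Its one-loop flow $\Lambda\,\di g_0/\di\Lambda=-2g_0^2$ was computed by Kosterlitz~\cite{Kos}, and agrees with the law $g^2\sim4\log\Lambda$ proved here.

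\subsection{Outline of the paper}

Section~\ref{sec:setting} defines the models and states the results. Theorem~\ref{thm:coupling} is proved in Section~\ref{sec:RG}, which contains the multiscale analysis. Theorems~\ref{thm:conv} and~\ref{thm:AF} are proved in Sections~\ref{sec:conv} and~\ref{sec:AF}.

\section{Setting and main results}\label{sec:setting}

\subsection{Mathematical setup}

Let $\hfrak=\CC^D\otimes\fock(L^2((0,\infty);\CC^2))$, where $\fock$ denotes the symmetric Fock space. We write $a_j,a_j^*$, $j=1,2$, for the annihilation and creation operators of the two components.

\begin{assumption}\label{as}
The function $\omega:(0,\infty)\to[m,\infty)$, $m>0$, is measurable and bounded on bounded sets, and $\omega(k)/k\to1$ as $k\to\infty$. The matrices $B_1,B_2$ are Hermitian, and the largest eigenvalue of $B_1$ is simple and equal to $1$. There are a Hermitian matrix $S$ and a unitary matrix $\sC$ with
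\[
[S,B_1]=\ii B_2,\qquad [S,B_2]=-\ii B_1,\qquad \sC(B_1,B_2,S)\sC^*=(B_1,-B_2,-S).
\]
\end{assumption}

A \emph{test function} is a real $L^2$ function with bounded support. For such $g$ we set
\[
w_j(g)=(a_j^*+a_j)\big(\sqrt{\omega/2}\,g\big),\qquad p_j(g)=\ii(a_j^*-a_j)\big(g/\sqrt{2\omega}\big),
\]
so that $[w_j(g),p_{j'}(g')]=\ii\delta_{jj'}\int gg'$. We regard $w(g)$, $p(g)$ and $B=(B_1,B_2)$ as vectors in the plane. A \emph{field} is a real linear combination $\Phi$ of these operators $w_j(g),p_j(g)$ and the identity, and $\e^{\ii\Phi}$ is a \emph{Weyl operator}.

A \emph{cut-off of size $\Lambda$} is a measurable function with $\one_{[0,\Lambda]}\le\chi\le\one_{[0,2\Lambda]}$. For $\lambda>0$ we define
\begin{equation}\label{eq:H}
H(\lambda,\chi)=\dG(\omega)-J\cdot w(\chi),\qquad J=\lambda B .
\end{equation}
This operator is self-adjoint on $\dom\dG(\omega)$ and bounded below. Without the cut-off its form factors are proportional to $\sqrt\omega$, so it belongs to Case 3. It commutes with the charge $Q=S+\int(w_1p_2-w_2p_1)\,\di k$, which rotates $B$, $w$ and $p$. It also commutes with $\sC$, extended to $\hfrak$ by $a_2\mapsto-a_2$.

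\begin{example}
The matrices $B=(\sigma_x,\sigma_y)$ satisfy Assumption~\ref{as}, and so do $B=(S_x,S_y)/s$ for any spin $s$. In~\eqref{eq:charged} only the $s$-waves interact. Label the $s$-wave of momentum $P$ by $k=P-m\arctan(P/m)$, so that $\di k=P^2\omega^{-2}\di P$. Then~\eqref{eq:charged} takes the form~\eqref{eq:H} with $\lambda^2=g^2/(2\pi^2)$.
\end{example}

\subsection{Renormalization of non-commuting GSB models of Case 3}

Formally, $\dG(\omega)=\frac12\int(\omega^2|p|^2+|w|^2)\,\di k$. If the modes $k<\mu\le\Lambda$ are frozen at $w=\xi\in\R^2$ and $p=0$, what remains is
\begin{equation}\label{eq:Hmu}
H_\mu(\xi)=\dG(\omega)-J\cdot\big(w(\chi\one_{[\mu,\infty)})+\mu\xi\big)+\tfrac\mu2|\xi|^2
\end{equation}
on $\hfrak_\mu=\CC^D\otimes\fock(L^2((\mu,\infty);\CC^2))$. Note that $H_0(\xi)=H(\lambda,\chi)$. For $\mu>0$, the function $\xi\mapsto\inf\operatorname{spec}H_\mu(\xi)$ is continuous, radial, and tends to infinity. We denote its minimum by $E_\mu$, and the largest modulus of a minimizer by $r_\mu=r_\mu(\lambda,\chi)$. For a sharp cut-off one has $r_\Lambda=\lambda$, so $r_\mu$ is the effective coupling at scale $\mu$.

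\begin{theorem}[Coupling constant renormalization]\label{thm:coupling}
Under Assumption~\ref{as} there are $\bar\mu,\bar\rho>0$ with the following property. Let $\mu_0\ge\bar\mu$ and $\rho\ge\bar\rho$. For every cut-off $\chi$ of sufficiently large size, there is exactly one $\lambda_\chi>0$ such that $r_{\mu_0}(\lambda_\chi,\chi)=\rho$.
\end{theorem}

The constants $\bar\mu,\bar\rho$ can be chosen so that the next two theorems hold as well. Fix $\mu_0$ and $\rho$, and put $\hat H_\chi=H(\lambda_\chi,\chi)-\inf\operatorname{spec}H(\lambda_\chi,\chi)$. All limits $\Lambda\to\infty$ below are uniform over the cut-offs $\chi$ of size $\Lambda$.

\begin{theorem}[Norm resolvent convergence]\label{thm:conv}
There are a Hilbert space $\hfrak_\infty$, a self-adjoint operator $H_\infty\ge0$ on it, a regular representation $W\mapsto W_\infty$ of the Weyl operators on it, unitaries $U_\chi:\hfrak\to\hfrak_\infty$, and constants $C,\sigma>0$, such that
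\[
\big\|U_\chi(\hat H_\chi+1)^{-1}U_\chi^*-(H_\infty+1)^{-1}\big\|\le C\Lambda^{-\sigma},
\]
and $U_\chi WU_\chi^*\to W_\infty$ strongly for every Weyl operator $W$. The rotations of the field are generated on $\hfrak_\infty$ by a charge $Q_\infty$, which has pure point spectrum and commutes with $H_\infty$.
\end{theorem}

\subsection{Asymptotic freedom and nontriviality}

The spectrum of $H_\infty$ alone cannot tell whether the limit interacts, so we look at the fields. Let $x(M)=M^{-1}w(\one_{[0,M]})$, the field at the source seen with resolution $1/M$. Its two components commute, so it has a distribution on $\R^2$ in every state. The renormalized \emph{van Hove model} with source $c\in\R^2$ is the operator $\dG(\omega)$ on Fock space, with $w(g)$ represented by $w(g)+c\int g$.

\begin{theorem}[Asymptotic freedom and nontriviality]\label{thm:AF}
One has $\lambda_\chi^2/\log\Lambda\to2/\pi^2$. Moreover, there are numbers $r(M)$ with $r(\mu_0)=\rho$ such that, on $\hfrak_\infty$,
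\begin{equation}\label{eq:circle}
\sup_{M\ge\mu_0}\big\|\big(|x(M)|-r(M)\big)(H_\infty+1)^{-1/2}\big\|\le C,\qquad \lim_{M\to\infty}\frac{r(M)^2}{\log M}=\frac2{\pi^2},
\end{equation}
with $C$ independent of $\rho$. The representation $W\mapsto W_\infty$ is disjoint from every direct sum or direct integral of van Hove representations, and in particular from the Fock representation. No eigenvector of $Q_\infty$ defines a quasi-free state.
\end{theorem}

\begin{remark}
We make no statement about the limit at fixed bare coupling, or about the $SU(2)$ symmetric model with three fields. We also do not obtain a closed formula for $H_\infty$.
\end{remark}

\section{Proof of coupling constant renormalization}\label{sec:RG}

Fix $\mu_*\ge1$ such that $\omega(k)\ge k/2$ for $k\ge\mu_*$, and $\omega(k)\le2\max\{k,\mu_*\}$ for all $k$. A \emph{scale} is a number in $[\mu_*,\Lambda]$. The substitution $k\to\mu k$ turns $\mu^{-1}H_\nu(\xi)$ into the operator $H_{\nu/\mu}(\xi)$ for the dispersion $\omega(\mu\,\cdot)/\mu$, the cut-off $\chi(\mu\,\cdot)$ and the same $\lambda$. Any scale can therefore be normalized to $1$.

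Operator identities are meant on the smooth vectors of $\dG(\omega)$. Since $\omega$ is bounded above and below on the support of any test function, these are also the smooth vectors of $H_\mu(\xi)$, and the fields and charges preserve them. Constants $C$ never depend on $\lambda,\chi,\Lambda,\xi$.

We write $\ev=(1,0)$, $E_0=\inf\operatorname{spec}H(\lambda,\chi)$, and
\[
\hat H_\mu(\xi)=H_\mu(\xi)-E_\mu\ge0,\qquad G_\mu(\xi)=1+\hat H_\mu(\xi)/\mu .
\]
The charge on $\hfrak_\mu$ is $Q_\mu$, and the charge of the modes in an interval $I$ is $Q_I$. A tilde denotes conjugation with $\e^{-\ii\xi\cdot p(\chi\one_I)}$:
\[
\tilde w(g)=w(g)-\xi\!\int\!\chi g,\qquad
\tilde\Gamma_I=\dG(\omega\one_I)-\xi\cdot w(\chi\one_I)+\tfrac12|\xi|^2\!\int_I\!\chi^2,
\]
and $\tilde Q_I=Q_I-\xi\wedge p(\chi\one_I)$. Note that $\pm\tilde Q_I\le\tilde\Gamma_I/\inf_I\omega$.

\subsection{Energy estimates}

The Heisenberg equations are
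\begin{equation}\label{eq:heis}
\begin{gathered}
\ii[H_\mu(\xi),w(g)]=p(\omega^2g),\qquad \ii[H_\mu(\xi),p(g)]=J\!\int\!\chi g-w(g),\\
\ii[H_\mu(s\ev),Q_\mu]=-\mu sJ_2 .
\end{gathered}
\end{equation}
For $t\in\R^2$, conjugating $\hat H_\mu(\xi)\ge0$ with $\e^{\ii t\cdot p(g)}$ gives the first of the inequalities
\begin{align}
&\hat H_\mu(\xi)+t\cdot\Big(w(g)-J\!\int\!\chi g\Big)+\tfrac12|t|^2\|g\|^2\ge0,\label{eq:pos1}\\
&\hat H_\mu(\xi)+\mu\,t\cdot(\xi-J)+\tfrac\mu2|t|^2=\hat H_\mu(\xi+t)\ge0.\label{eq:pos2}
\end{align}
From~\eqref{eq:pos1} and its analogue for $\e^{\ii t\cdot w(g)}$ we get
\begin{equation}\label{eq:shift}
\pm\Big(w_j(g)-J_j\!\int\!\chi g\Big)\le\|g\|\,(\hat H_\mu(\xi)+1),\qquad \pm p_j(\omega g)\le\|g\|\,(\hat H_\mu(\xi)+1).
\end{equation}
Letting $t\to0$ shows that, along any minimizing sequence for $\hat H_\mu(r_\mu\ev)$,
\begin{equation}\label{eq:mean}
\langle J\rangle\to r_\mu\ev,\qquad\langle w(g)\rangle\to r_\mu\ev\!\int\!\chi g .
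\end{equation}
In particular $r_\mu\le\lambda$.

\begin{lemma}[Comparison of two scales]\label{lem:comp}
Let $\mu$ be a scale, let $\nu<\mu$ be a scale or zero, and put $I=[\nu,\mu]$ and $x(\mu)=\mu^{-1}(\nu\xi+w(\one_I))$. Then $0\le E_\mu-E_\nu\le2\mu$ and
\begin{equation}\label{eq:comp}
\hat H_\nu(\xi)+2\mu\ \ge\ \hat H_\mu(x(\mu))+\frac\nu\mu(\tilde\Gamma_I+2\mu)\ \ge\ \hat H_\mu(x(\mu))+\frac{\nu\mu\,|x(\mu)-\xi|^2}{2(\mu-\nu)} .
\end{equation}
\end{lemma}

\begin{proof}
Expanding the squares gives
\[
H_\nu(\xi)=H_\mu(x(\mu))+F,\qquad F=\tilde\Gamma_I-\tfrac\mu2|x(\mu)-\xi|^2 .
\]
Putting the modes in $I$ into the ground state of $\tilde\Gamma_I$ reduces $H_\nu(\xi)$ to $H_\mu(\xi)$, so $E_\nu\le E_\mu$. For orthonormal test functions $g_l$ supported in $I$, Bessel's inequality gives $\dG(\omega\one_I)\ge\sum_{j,l}a_j^*(\sqrt\omega g_l)a_j(\sqrt\omega g_l)$, that is,
\begin{equation}\label{eq:bessel}
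\tilde\Gamma_I\ge\sum_l\Big(\tfrac12|\tilde w(g_l)|^2+\tfrac12|p(\omega g_l)|^2-\int\omega g_l^2\Big).
\end{equation}
With the single function $g_1\propto\one_I$ this yields $\mu^2|x(\mu)-\xi|^2\le2(\mu-\nu)(\tilde\Gamma_I+2\mu)$. The claims follow.
\end{proof}

We also need powers of the energy above $1$. Put $T=\hat H_\nu(\xi)+1$ and $\|\Psi\|_s=\|T^s\Psi\|$. We will repeatedly use
\begin{equation}\label{eq:trick}
\|A\Psi\|_{s+1}\le\|AT\Psi\|_s+\|[T,A]\Psi\|_s .
\end{equation}

\begin{lemma}[Regularity]\label{lem:reg}
\textup{(a)} Let $\Phi,\Phi'$ be fields. Suppose that $\Phi^2$, $\Phi'^2$, $\pm\ii[T,\Phi]$, $\pm\ii[T,\Phi']$ are at most $C_0T$, and that the number $[\Phi,[T,\Phi']]$ has modulus at most $C_0$. Then, with $C$ depending only on $C_0$,
\[
\|\Phi\Psi\|_{1/2}\le C\|\Psi\|_1,\qquad\|\Phi\Phi'\Psi\|_{1/2}\le C\|\Psi\|_{3/2}.
\]
\textup{(b)} In the setting of Lemma~\ref{lem:comp}, with an absolute constant $C$,
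\[
(\hat H_\mu(x(\mu))+\mu)^{2s}\le C(\hat H_\nu(\xi)+\mu)^{2s}\qquad\text{for }0\le s\le\tfrac32 .
\]
\end{lemma}

\begin{proof}
(a) Both bounds follow from~\eqref{eq:trick} with $s=-\frac12$. For the second, use the first together with $[T,\Phi\Phi']=[T,\Phi]\Phi'+[T,\Phi']\Phi+[\Phi,[T,\Phi']]$.

(b) Normalize $\mu=1$, and put $x=x(1)$, $A=\hat H_1(x)$ and $\dot x=p(\omega^2\one_I)$. Lemma~\ref{lem:comp} gives $0\le A\le2T$, and $F\le T$. Apply~\eqref{eq:bessel} to an orthonormal basis of the span of $\one_I$ and $\omega\one_I$ with $g_1\propto\one_I$. This gives $|\dot x|^2\le C(F+C)\le CT$. By~\eqref{eq:heis} and~\eqref{eq:shift}, part (a) applies to $\dot x$.

Now $\ii[T,A]=(x-J)\cdot\dot x+c$ with a number $|c|\le4$, and $\pm(x-J)_j\le A+1$ by~\eqref{eq:pos2}. Hence $\|[T,A]\Psi\|_{-1/2}\le C\|\Psi\|_1$, and~\eqref{eq:trick} gives
\begin{equation}\label{eq:A}
\|A\Psi\|_{1/2}\le C\|\Psi\|_{3/2}.
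\end{equation}
Since $A\le2T$, this proves the case $s=\frac32$. Smaller $s$ follow by operator monotonicity.
\end{proof}

\subsection{Stable scales and local observables}

From now on $q=5/4$. What matters is that $1<q<3/2$.

\begin{definition}
A scale $\mu\le\Lambda/2$ is \textbf{stable} if
\begin{itemize}
\item[(S1)] $\hat H_\mu(\xi)\ge\frac\mu4(|\xi|-r_\mu)^2$ for all $\xi$;
\item[(S2)] the spectral subspace of $\hat H_\mu(r_\mu\ev)$ for $[0,\mu/4]$ is spanned by one unit vector $\Omega_\mu$.
\end{itemize}
With $G=G_\mu(r_\mu\ev)$, the \textbf{defect} of $\mu$ is
\[
\delta_\mu=\big\|G^{-q}(J_1-r_\mu)G^{-q}\big\|+\big\|G^{-q}\big(Q_\mu/r_\mu-p_2(\chi\one_{[\mu,\infty)})\big)G^{-q}\big\| .
\]
\end{definition}

A small defect means that the radial source is frozen and that the charge is carried by the tangential momentum of the field.

\begin{definition}
For a scale $M$, let $\cA_M$ be the space of polynomials $O(\xi)$ with the following two properties. The coefficients are symmetric elements of the algebra generated by the matrices, fields and charges on $\hfrak_M$. For all rotations $R_\theta$, one has $\e^{\ii\theta Q_M}O(R_\theta\xi)\e^{-\ii\theta Q_M}=O(\xi)$. We call $O$ \textbf{even} if $\sC\,O(\xi_1,-\xi_2)\,\sC^*=O(\xi)$.

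For $\mu<M$ we identify $O$ with the polynomial $\xi\mapsto O(x(M))$ on $\hfrak_\mu$, so that $\cA_M\subset\cA_\mu$. We set
\[
[O]_\mu=\inf_{c\in\R}\sup_{\xi}\big\|G_\mu(\xi)^{-q}(O(\xi)-c)G_\mu(\xi)^{-q}\big\| .
\]
\end{definition}

Lemma~\ref{lem:reg}(b) gives $[O]_\nu\le C[O]_\mu$ for $\nu<\mu$. An important even element of $\cA_\Lambda$ is $\partial_\lambda H=-B\cdot(w(\chi\one_{[\Lambda,\infty)})+\Lambda\xi)$. If $O\in\cA_M$ and $g$ is supported in $[\mu,M]$, then on $\hfrak_\mu$
\begin{equation}\label{eq:local}
[w(g),O]=0,\qquad \ii\mu[p_j(g),O]=\partial_{\xi_j}O\int g,\qquad \ii[Q_\mu,O(s\ev)]=-s\,\partial_{\xi_2}O(s\ev).
\end{equation}

If $\mu$ is stable, then for $s$ near $r_\mu$ the operator $H_\mu(s\ev)$ has a simple isolated ground state $\Omega(s)$. The \textbf{slope} of $O\in\cA_{2\mu}$ is
\[
\beta_\mu(O)=\mu^{-1}\partial_s\langle\Omega(s),O(s\ev)\Omega(s)\rangle\big|_{s=r_\mu}.
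\]

\begin{lemma}\label{lem:stable}
\textup{(a)} If $\mu$ is stable and $\nu<\mu$ is a scale, then $r_\nu\le r_\mu+3$.

\textup{(b)} Suppose that \textup{(S2)} holds and that $\pm(J_1-r_\mu)\le\varepsilon G_\mu(r_\mu\ev)$ with $\varepsilon\le\frac1{10}$. Then \textup{(S1)} holds for $||\xi|-r_\mu|\le1/(10\varepsilon)$.

\textup{(c)} If $\mu$ is stable and $O\in\cA_{2\mu}$, then $|\beta_\mu(O)|\le C[O]_\mu/\mu$ and
\begin{equation}\label{eq:slope}
\beta_\mu(O)=2\Re\big\langle\hat H_\mu(r_\mu\ev)^{-1}(w_1(g)-r_\mu)\Omega_\mu,\,O(r_\mu\ev)\Omega_\mu\big\rangle,\qquad g=\mu^{-1}\one_{[\mu,2\mu]} .
\end{equation}
\end{lemma}

\begin{proof}
(a) Take a minimizing sequence for $\hat H_\nu(r_\nu\ev)$. Then $\langle x(\mu)\rangle\to r_\nu\ev$ by~\eqref{eq:mean}. On the other hand, $\limsup\langle(|x(\mu)|-r_\mu)^2\rangle\le8$ by~\eqref{eq:comp} and (S1).

(b) Normalize $\mu=1$. For a unit vector $\Psi$ put $y^2=\langle\hat H_1(r_1\ev)\rangle$. The part $\Psi^\perp$ orthogonal to $\Omega_1$ satisfies $\|G^{1/2}\Psi^\perp\|^2\le5y^2$. Since $J_1-r_1$ has mean zero in $\Omega_1$, we get $|\langle J_1-r_1\rangle|\le5\varepsilon(y+y^2)$. By~\eqref{eq:pos2},
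\[
\langle\hat H_1((r_1+t)\ev)\rangle\ge y^2-5\varepsilon|t|(y+y^2)+\tfrac12t^2\ge\tfrac14t^2 .
\]

(c) Conjugation with $\e^{-\ii\mu tp_1(g)}$ maps $O((r_\mu+t)\ev)$ to $O(r_\mu\ev)$. It maps $H_\mu((r_\mu+t)\ev)$ to $H_\mu(r_\mu\ev)-\mu tw_1(g)$ plus a number. First order perturbation theory gives~\eqref{eq:slope}. For $\mu=1$, the left vector in~\eqref{eq:slope} has bounded norm $\|\cdot\|_{3/2}$, by (S2) and Lemmas~\ref{lem:comp} and~\ref{lem:reg}(a). This gives the bound.
\end{proof}

\subsection{Scales close to the cut-off}

The next lemma starts the induction.

\begin{lemma}\label{lem:base}
For every $\kappa\ge2$ there is $C_\kappa$ such that, for $\lambda\ge C_\kappa$, every scale $\mu\in[\Lambda/\kappa,\Lambda/2]$ is stable and satisfies
\begin{gather}
\mu^{-1}\tilde\Gamma_{[\mu,\infty)}+(|\xi|-\lambda)^2\le C_\kappa G_\mu(\xi),\label{eq:base1}\\
|r_\mu-\lambda|+\delta_\mu+|\beta_\mu(\partial_\lambda H)+1|\le C_\kappa/\lambda,\qquad[\partial_\lambda H]_\mu\le C_\kappa\mu .\label{eq:base2}
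\end{gather}
\end{lemma}

\begin{proof}
Normalize $\mu=1$ and let constants depend on $\kappa$. Put $\Lambda'=\int\chi^2$, $\tilde\Gamma=\tilde\Gamma_{[1,\infty)}$, $\tilde z=\tilde w(\chi\one_{[1,\infty)})/\Lambda'$ and $z=\xi+\tilde z$. Expanding the squares gives
\begin{equation}\label{eq:baseid}
H':=H_1(\xi)+\tfrac{\Lambda'}2\lambda^2=\Big(\tilde\Gamma-\tfrac{\Lambda'}2|\tilde z|^2\Big)+\tfrac{\Lambda'}2(|z|-\lambda)^2+\Lambda'\lambda\,(|z|-B\cdot z).
\end{equation}
The last term is nonnegative. By~\eqref{eq:bessel}, the first term plus $4\Lambda$ is at least $(\tilde\Gamma+4\Lambda)/\Lambda'\ge\Lambda'|\tilde z|^2/(2\Lambda'-2)$.

Let $v$ be the normalized top eigenvector of $B_1$. Then $\langle v,Bv\rangle=\ev$. Testing with $\xi=\lambda\ev$ and the product of $v$ with the ground state of $\tilde\Gamma$ gives $E_1\le-\Lambda'\lambda^2/2$. Therefore
\begin{equation}\label{eq:baselow}
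\begin{gathered}
\tilde\Gamma+|\tilde z|^2+(|z|-\lambda)^2+\lambda(|z|-B\cdot z)\le CG_1(\xi),\\
\hat H_1(\xi)\ge\tfrac12(|\xi|-\lambda)^2-C .
\end{gathered}
\end{equation}
This proves~\eqref{eq:base1} and $|r_1-\lambda|\le C$. Since $\partial_\lambda H=-\Lambda'B\cdot z$, it also gives
\begin{equation}\label{eq:dlam}
\pm(\partial_\lambda H+\Lambda'\lambda)\le CG_1(\xi).
\end{equation}

\emph{The defect.} From now on $\xi=r\ev$ with $r=r_1$, and $G=G_1(r\ev)$. Let $P(z)$ be the top eigenprojection of $B\cdot z$, and $P=P(\ev)$. Then $\|P(z)-P\|\le C|z-\lambda\ev|/\lambda$. For $|z|\ge\lambda/2$ we also have $1-P(z)\le C\lambda^{-1}(|z|-B\cdot z)$. Hence, for all $z$,
\begin{equation}\label{eq:align}
1-P\le C\lambda^{-2}\big(\lambda(|z|-B\cdot z)+|z-\lambda\ev|^2\big)\le C\lambda^{-2}G .
\end{equation}
So $0\le\lambda-J_1\le CG/\lambda$. By~\eqref{eq:mean} we get $|r-\lambda|\le C/\lambda$, and then $\pm(J_1-r)\le CG/\lambda$. Moreover $Q_1-rp_2(\chi\one_{[1,\infty)})=S+\tilde Q_{[1,\infty)}$ lies between $\pm CG$. Thus $\delta_1\le C/\lambda$.

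\emph{The gap.} Consider $H_{\rm q}=\tilde\Gamma-\frac{\Lambda'}2\tilde z_2^2$. We use \cite[Theorems 1 and 2]{NNS}: a quadratic Hamiltonian with one-body operator $\mathsf h\ge c>0$ and finite rank pairing operator $\mathsf k$, with $\|\mathsf h^{-1/2}\mathsf k\mathsf h^{-1/2}\|<1$, is mapped by a Bogoliubov unitary to a second quantized operator plus a constant. Here the norm equals $(\Lambda'-1)/(\Lambda'+1)$. So $H_{\rm q}$ has a unique ground state $\Omega_{\rm q}$, which is Gaussian, and its gap is the lowest classical frequency.

In the first component the frequencies are at least $\frac12$. In the second, their squares form the spectrum of the form
\[
\textstyle\int u^2-\Lambda'c^2=\int(u-c\chi)^2+c^2,\qquad c=\int\chi u/\Lambda',
\]
on $L^2((1,\infty),\omega^{-2}\di k)$. Since $\|u/\omega\|\le2\|u-c\chi\|+2|c|$, the gap is at least $\frac13$. Also $\tilde\Gamma\le C(H_{\rm q}+C)$ and $\inf H_{\rm q}\le0$, so all moments of $\tilde z$ in $\Omega_{\rm q}$ are bounded.

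Put $\theta=\tilde z_2/\lambda$. The expectation of $H'$ in $\e^{-\ii\theta S}(v\otimes\Omega_{\rm q})$ is
\[
\big\langle\Omega_{\rm q},\big(\tilde\Gamma-\tfrac{\Lambda'}2|\tilde z|^2+\tfrac{\Lambda'}2|z-\lambda R_\theta\ev|^2\big)\Omega_{\rm q}\big\rangle+O(\lambda^{-1}),
\]
and $z-\lambda R_\theta\ev=\tilde z_1\ev+O((1+\tilde z_2^2)/\lambda)$. Hence $\inf H'\le\inf H_{\rm q}+C/\lambda$.

Conversely, $|(|z|-\lambda)^2-\tilde z_1^2|\le C(1+|\tilde z|)^3/\lambda$. On the spectral subspace $\{G\le2\}$ the fourth moment of $\tilde z$ is bounded, by Lemma~\ref{lem:reg}(a). On this subspace, \eqref{eq:baseid} and~\eqref{eq:align} therefore give $H'\ge H_{\rm q}+(1-P)-C/\lambda$ as forms. The min--max principle yields (S2) for large $\lambda$. Then (S1) follows from Lemma~\ref{lem:stable}(b) and~\eqref{eq:baselow}.

\emph{The slope.} By the Feynman--Hellmann formula, $\beta_1(\partial_\lambda H)$ is the mixed derivative $\partial_s\partial_\lambda$ of the ground state energy of $H_1(s\ev)$. Differentiating in the other order gives
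\[
\beta_1(\partial_\lambda H)=-\langle\Omega_1,B_1\Omega_1\rangle-2\Re\langle\partial_\lambda\Omega_1,(J_1-r)\Omega_1\rangle,
\]
where the derivative is taken at fixed $s$. By (S2) and~\eqref{eq:dlam}, $\|G^{1/2}\partial_\lambda\Omega_1\|\le C$. So the right side is $-1+O(1/\lambda)$.
\end{proof}

\subsection{The Gaussian limit}\label{sec:gauss}

In this subsection we consider a sequence, indexed by $n$, of parameters $\lambda,\chi$ and stable scales $\mu$ such that
\begin{equation}\label{eq:seq}
\mu\to\infty,\qquad\Lambda/\mu\to\infty,\qquad r_\mu\to\infty,\qquad\delta_\mu\to0 .
\end{equation}
We normalize $\mu=1$, write $r=r_\mu$, and usually omit the index $n$. Fix $\nu\in(0,1]$ and a bounded real sequence $h$, with $h=0$ if $\nu=1$. After the normalization, $\omega(k)/k\to1$ uniformly on $[\nu,\infty)$. Put
\[
\sH_n=\hat H_\nu((r+h)\ev),\qquad\sH_n^1=\hat H_1(r\ev),\qquad\tilde J=J-r\ev .
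\]
Tildes now refer to $\xi=r\ev$. Constants may depend on $\nu$ and $\sup|h|$, unless they are called absolute.

A sequence $(\Psi_n)$ is \emph{$s$-bounded} if $\|(\sH_n+1)^s\Psi_n\|$ is bounded. It is \emph{tame} if it is bounded and has uniformly bounded spectral support. By~\eqref{eq:shift}, \eqref{eq:comp} and~\eqref{eq:bessel}, Lemma~\ref{lem:reg}(a) applies uniformly in $n$ to $\tilde w(g)$ and $p(g)$, for every fixed test function $g$.

Define
\[
Y=x(1)-r\ev=\nu h\ev+\tilde w(\one_{[\nu,1]}),\qquad\Sigma=\exp\big(-\ii Y\cdot p(\one_{[1,2]})\big).
\]
For $g$ supported in $[1,\infty)$, the unitary $\Sigma$ commutes with $p(g)$, and $\Sigma^*w(g)\Sigma=w(g)+Y\int_1^2g$. In particular
\begin{equation}\label{eq:shear}
O(x(1))=\Sigma^*\,O(r\ev)\,\Sigma\qquad\text{for }O\in\cA_2\subset\cA_1 .
\end{equation}

\begin{lemma}\label{lem:shear}
If $(\Psi_n)$ is $\frac32$-bounded, then $\|(\sH^1_n+1)^{3/2}\Sigma\Psi_n\|$ is bounded. The matrix elements of $\tilde J_1$ and of $Q_\nu/r-p_2(\chi\one_{[\nu,\infty)})$ between $\frac32$-bounded sequences tend to zero.
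\end{lemma}

\begin{proof}
We have $A:=\Sigma^*\sH_n^1\Sigma=\hat H_1(x(1))+Y\cdot\tilde w(\one_{[1,2]})$. So $0\le A\le C(\sH_n+1)$. By~\eqref{eq:A} and Lemma~\ref{lem:reg}(a), $A\Psi_n$ is $\frac12$-bounded. This proves the first claim.

Next, $\Sigma$ commutes with $J$, and
\[
Q_\nu-rp_2(\chi\one_{[\nu,\infty)})=\Sigma^*\big(Q_1-rp_2(\chi\one_{[1,\infty)})\big)\Sigma-Y\wedge p(\one_{[1,2]})+\tilde Q_{[\nu,1]} .
\]
The last two terms lie between $\pm C(\sH_n+1)$. The second claim follows from $\delta_\mu\to0$ and $r\to\infty$.
\end{proof}

Fix a free ultrafilter, and take all limits in $n$ along it. In the Hilbert space ultraproduct of the spaces $\hfrak_\nu$, let $\cH_0$ be the set of classes of tame sequences, and let $\cH$ be its closure. The space $\cH$ contains the class of every $s$-bounded sequence with $s>0$. The resolvents of $\sH_n$ define a self-adjoint operator $\sH\ge0$ on $\cH$, and $\cH_0$ consists of its vectors of bounded spectral support.

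By Lemma~\ref{lem:reg}(a), $\tilde w(g)$ and $p(g)$ induce operators from $\cH_0$ to $\dom\sH^{1/2}$, for which we keep the same symbols. They satisfy the canonical commutation relations as forms on $\cH_0$. By~\eqref{eq:shift}, $\tilde J$ induces a form on $\cH_0$. For $\R^2$-valued test functions we write $p(\phi)=\sum_jp_j(\phi_j)$, and likewise for $\tilde w$.

Let $\kf=L^2((\nu,\infty),k^{-2}\di k;\CC^2)$. Define $\Theta\ge0$ on $\kf$ by the closed form
\begin{equation}\label{eq:Theta}
\|\Theta\phi\|^2_\kf=\int_\nu^\infty|\phi_1|^2\,\di k+\int_\nu^\infty|\phi_2-\phi_2(\infty)|^2\,\di k+\nu|\phi_2(\infty)|^2 .
\end{equation}
Its domain consists of the $\phi$ for which $\phi_1$ and $\phi_2-\phi_2(\infty)$ belong to $L^2(\di k)$, for some constant $\phi_2(\infty)$. The Cauchy--Schwarz inequality gives $\Theta\ge\nu/2$. The operator $\Theta^2$ acts by $\Theta^2\phi=k^2(\phi_1,\phi_2-\phi_2(\infty))$. Its domain is given by the conditions that this vector lies in $\kf$ and that
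\begin{equation}\label{eq:bc}
\int_\nu^\infty(\phi_2-\phi_2(\infty))\,\di k=\nu\phi_2(\infty).
\end{equation}

\begin{lemma}[Gaussian limit]\label{lem:fock}
There is a factorization $\cH=\fock(\kf)\otimes\cK$ in which $\sH=\dG(\Theta)\otimes1+1\otimes\sH_\cK$ with $\sH_\cK\ge0$. For test functions $\phi$,
\begin{equation}\label{eq:fields}
u(\phi):=\tilde w(k^{-2}\phi)=\tfrac1{\sqrt2}(b^*+b)(\Theta^{-1/2}\phi),\qquad p(\phi)=\tfrac\ii{\sqrt2}(b^*-b)(\Theta^{1/2}\phi),
\end{equation}
where $b,b^*$ are the annihilation and creation operators on $\fock(\kf)$. The ultraproducts of the corresponding Weyl operators act on $\cH$ as the exponentials of these fields, and they act irreducibly on $\fock(\kf)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:shift}, the forms $u(\phi)$ and $p(\phi)$ lie between $\pm C\|\phi\|_\kf(\sH+1)$. They therefore extend to all real $\phi\in\kf$, including constants. From~\eqref{eq:heis} and Lemma~\ref{lem:shear} we obtain, as forms on $\cH_0$,
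\[
\ii[\sH,u(\phi)]=p(\phi),\qquad\ii[\sH,p_j(g)]=\tilde J_j\!\int\! g-\tilde w_j(g),\qquad\ii[\sH,p_2(1)]=-\nu\tilde J_2,\qquad\tilde J_1=0 .
\]
Fix $\Psi,\Psi'\in\cH_0$, and write $\langle\Psi',u(\phi)\Psi\rangle=\langle\phi,U\rangle_\kf$. By~\eqref{eq:shift}, the function $U_j-\langle\Psi',\tilde J_j\Psi\rangle$ lies in $L^2(\di k)$. So $U\in\dom\Theta$ and $U_2(\infty)=\langle\Psi',\tilde J_2\Psi\rangle$. The second and third equations now say that $\langle\Psi',\ii[\sH,p(\phi)]\Psi\rangle=-\langle\Theta\phi,\Theta U\rangle_\kf$ for real $\phi\in\dom\Theta$. Hence $\ii[\sH,p(\phi)]=-u(\Theta^2\phi)$ for $\phi\in\dom\Theta^2$.

Let $\kf_0$ be the space of vectors of bounded spectral support for $\Theta$. For real $\psi\in\kf_0$ define the form $b(\psi)=2^{-1/2}(u(\Theta^{1/2}\psi)+\ii p(\Theta^{-1/2}\psi))$, and extend antilinearly. Then $\e^{\ii t\sH}b(\psi)\e^{-\ii t\sH}=b(\e^{\ii t\Theta}\psi)$. Taking Fourier transforms in $t$ shows that $b(\psi)$ lowers the energy by a bounded amount that is at least $\nu/2$. Consequently $b(\psi)$ and its adjoint form are operators from $\cH_0$ to $\cH_0$.

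The commutation relations extend from test functions to $\kf_0$, one argument at a time. Indeed, one factor maps $\cH_0$ into $\dom\sH^{1/2}$, and the other converges as a form on $\dom\sH^{1/2}$. Thus $b$ and $b^*$ satisfy the canonical commutation relations on $\cH_0$.

Let $\cK$ be the closure of the joint kernel of the $b(\psi)$ in $\cH_0$. Applying creation operators embeds $\fock(\kf)\otimes\cK$ isometrically in $\cH$, and $\sH$ has the stated form on this subspace. Its orthogonal complement reduces $\sH$, and the part of the complement that lies in $\cH_0$ is invariant under the $b(\psi)$. If this part were nonzero, finitely many annihilation operators would produce a nonzero vector of $\cK$ in it, because $\sH\ge0$. So the complement is trivial.

Formula~\eqref{eq:fields} follows by continuity. By~\eqref{eq:shift}, Weyl operators preserve $\frac12$-boundedness, so their ultraproducts preserve $\cH$. The generators extend the fields~\eqref{eq:fields}, which are essentially self-adjoint on $\cH_0$.

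For irreducibility it suffices that the complex span of the test functions is dense in $\dom\Theta^{1/2}$. Only the constant $(0,1)$ needs attention. The vectors $\phi^M=(0,\one_{[M,\infty)})$ satisfy $\|\phi^M\|\to0$ and $\|\Theta^{1/2}\phi^M\|^2\le\|\phi^M\|\|\Theta\phi^M\|\le1$. So $(0,\one_{[\nu,M]})\to(0,1)$ weakly in $\dom\Theta^{1/2}$, which is enough.
\end{proof}

Two fields of the Gaussian limit are localized at the source. For $M\ge2$ put
\[
\Phi_1^M=\tilde w_1(\one_{[\nu,M]}),\qquad\Phi_2^M=p_2(M^{-1}k^2\one_{[M,2M]}).
\]
For $\psi\in\dom\Theta^q$ we will define
\[
\alpha_1(\psi)=\int_\nu^\infty k^{-1/2}\psi_1\,\di k,\qquad\alpha_2(\psi)=(\Theta^{1/2}\psi)_2(\infty).
\]

\begin{lemma}\label{lem:boundary}
The functionals $\alpha_j$ extend continuously from $\kf_0$ to $\dom\Theta^q$. With $\mathsf G=1+\dG(\Theta)/\nu$ and an absolute constant $C$,
\[
\|\mathsf G^{-q}\Phi_j^M\mathsf G^{-q}\|\le C\nu .
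\]
As $M\to\infty$, these operators converge weakly and define forms $\Phi_j$. They satisfy $[\Phi_1,b^*(\psi)]=2^{-1/2}\alpha_1(\psi)$ and $[\Phi_2,b^*(\psi)]=-\ii2^{-1/2}\alpha_2(\psi)$.
\end{lemma}

\begin{proof}
Let $\langle\phi\rangle_M$ be the average of $\phi_2$ over $[M,2M]$. For $M\ge\nu$,
\[
|\langle\phi\rangle_M|\le2M^{1/2}\|\phi\|,\qquad|\langle\phi\rangle_M-\phi_2(\infty)|\le M^{-1/2}\|\Theta\phi\| .
\]
Use the first bound for $M\le M_0=2\|\Theta\phi\|/\|\phi\|$, and compare with $\langle\phi\rangle_{M_0}$ for larger $M$. This gives $|\langle\phi\rangle_M|\le C\|\phi\|^{1/2}\|\Theta\phi\|^{1/2}$. Summing over dyadic spectral components yields
\[
|\langle\Theta^{1/2}\psi\rangle_M|\le C\nu^{1-q}\|\Theta^q\psi\| .
\]
The same bound holds for $|\int_\nu^Mk^{-1/2}\psi_1\,\di k|$, by the Cauchy--Schwarz inequality. Hence $\Phi_j^M=(b^*+b)(f_j^M)$, where the vectors $\Theta^{-q}f_j^M$ have norm at most $C\nu^{1-q}$ and converge weakly. The claims follow from the standard bound $\|b(f)\Psi\|\le\|\Theta^{-q}f\|\,\|\dG(\Theta)^q\Psi\|$.
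\end{proof}

Now let $\nu=1$. The class $\Omega$ of the ground states of $\sH_n^1$ is annihilated by all $b(\psi)$. We identify $\fock(\kf)$ with the subspace that the creation operators generate from $\Omega$.

Let $O_n\in\cA_{M_n}$ with $M_n\to\infty$, and suppose that the operators $(\sH_n+1)^{-q}O_n(r\ev)(\sH_n+1)^{-q}$ have norm at most $2$. Their ultraproduct defines a form $X$ on $\dom\sH^q$. Since $q<\frac32$,
\begin{equation}\label{eq:X}
X(\Psi',\Psi)=\lim_n\langle\Psi_n',O_n(r\ev)\Psi_n\rangle\qquad\text{for $\tfrac32$-bounded sequences.}
\end{equation}

\begin{lemma}[Liouville theorem]\label{lem:liouville}
On $\fock(\kf)$ one has $X=c_0+c_1\Phi_1+c_2\Phi_2$, where the real numbers $c_j$ are bounded by an absolute constant. If the $O_n$ are even, then $c_2=0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:local}, for large $n$ the operator $O_n(r\ev)$ commutes with each of
\[
\tilde w_j(g),\qquad p_j(g)\ \text{ with }\textstyle\int g=0,\qquad Q_1/r+p_2(\one_{[1,2]}).
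\]
Let $A$ be one of these. By~\eqref{eq:shift} and the bound on the defect, $\|A\Psi\|_{-3/2}\le C\|\Psi\|_{3/2}$. By~\eqref{eq:heis}, the commutator $\ii[\sH_n,A]$ is a field, because the terms with $J$ are absent or cancel. So $\|[\sH_n,A]\Psi\|_{1/2}\le C\|\Psi\|_1$. Three applications of~\eqref{eq:trick} show that $A$ maps tame sequences to $\frac32$-bounded ones.

By~\eqref{eq:X}, the form $X$ therefore commutes on $\cH_0$ with the limit of $A$. For the third operator this limit is $p_2(1+\one_{[1,2]})$, by Lemma~\ref{lem:shear}.

The set of $\psi$ for which $X$ commutes with $(b^*+b)(\psi)$ is closed in $\dom\Theta^q$. Test functions are dense in $L^2(\di k)$. Test functions with integral zero are dense in $\{g\in L^2(k^2\di k):\int g=0\}$. In view of~\eqref{eq:Theta} and~\eqref{eq:bc}, it follows that $X$ commutes
\begin{itemize}
\item with $u(\phi)$, for all real $\phi\in\dom\Theta$ with $\phi_2(\infty)=0$;
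\item with $p(\phi)$, for all real $\phi\in\dom\Theta^2$ with $\int\phi_1\,\di k=0$.
\end{itemize}
Thus, for real $\psi\in\kf_0$ in the $j$-th component,
\begin{equation}\label{eq:commX}
[X,b(\psi)]=(-1)^j[X,b^*(\psi)],\qquad\text{and both sides vanish if }\alpha_j(\psi)=0 .
\end{equation}
Hence the $l$-linear form
\[
X_l(\psi_1,\dots,\psi_l)=X\big(\Omega,b^*(\psi_1)\cdots b^*(\psi_l)\Omega\big)
\]
depends on each argument only through $\alpha=(\alpha_1,\alpha_2)\in\CC^2$. This remains true on $\dom\Theta^q$, because
\begin{equation}\label{eq:Xl}
|X_l(\psi_1,\dots,\psi_l)|\le C_l\sum_i\|\Theta^q\psi_i\|\prod_{i'\ne i}\|\psi_{i'}\| .
\end{equation}

For every $E\ge1$ we now find vectors with $\alpha(\psi)=(1,0)$ and $\alpha(\psi)=(0,1)$ such that $\|\Theta^s\psi\|\le CE^{s-1}$ for $0\le s\le q$. For the first, take $\psi=(E^{-1}k^{1/2}\one_{[E,2E]},0)$. For the second, take $\psi=\Theta^{-1/2}\phi$ with $\phi=(0,\one_{[2E,\infty)}-\one_{[E,2E]})$. Indeed, $\|\Theta\phi\|\le CE^{1/2}$. Since $\phi$ is orthogonal in $\kf$ to the constants, duality gives $\|\Theta^{-1}\phi\|\le\|k^{-2}\phi\|_{L^2(\di k)}\le CE^{-3/2}$. Interpolation gives the required bounds.

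Inserting these vectors in~\eqref{eq:Xl} bounds the coefficients of $X_l$ by $C_lE^{q-l}$. Letting $E\to\infty$, we get $X_l=0$ for $l\ge2$.

Put $c_0=X(\Omega,\Omega)$, and choose $c_1,c_2$ so that $c_1\Phi_1+c_2\Phi_2$ reproduces $X_1$. They are bounded, by~\eqref{eq:Xl} with $E=1$. By~\eqref{eq:commX}, every iterated commutator of $X-c_0-c_1\Phi_1-c_2\Phi_2$ with creation and annihilation operators has zero expectation in $\Omega$. These expectations determine all matrix elements on a core, so this form vanishes. The $c_j$ are real because $X$ is symmetric.

Finally, suppose that the $O_n$ are even. The limit of $\sC$ preserves $X$, fixes $\Omega$ up to a phase, and changes the sign of the second field component. So $c_2=0$.
\end{proof}

\subsection{One renormalization step}

\begin{proposition}\label{prop:step}
There is an absolute constant $C_*\ge1$ such that, for all $L\ge2$ and $\eta>0$, there is $\kappa\ge L\mu_*$ with the following property. Let $\mu$ be stable, with
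\[
\mu\ge\kappa,\qquad\Lambda\ge\kappa\mu,\qquad r_\mu\ge\kappa,\qquad\delta_\mu\le1/\kappa .
\]
Then $\nu=\mu/L$ is stable, $|r_\nu-r_\mu|\le1$, and every $O\in\cA_{\kappa\mu}$ satisfies
\begin{align}
[O]_\nu&\le C_*L^{-1}[O]_\mu,\label{eq:step1}\\
|\beta_\nu(O)-\beta_\mu(O)|&\le\eta\,[O]_\mu/\mu,\label{eq:step2}\\
[O]_\nu&\le C_*\big(\nu|\beta_\nu(O)|+L^{-q}[O]_\mu\big)\qquad\text{if $O$ is even.}\label{eq:step3}
\end{align}
\end{proposition}

\begin{proof}
If the statement fails for some $L$ and $\eta$, there is a sequence of counterexamples with $\kappa\to\infty$. It satisfies~\eqref{eq:seq}. We use the notation of Section~\ref{sec:gauss} with $\nu=1/L$, and show that all conclusions hold for almost all $n$ in the sense of the ultrafilter.

\emph{Step 1: the gap.} Let $h$ be any bounded sequence. Write $\hfrak_\nu=\hfrak_1\otimes\mathcal S$, where $\mathcal S$ is the Fock space of the modes in $[\nu,1]$. Put $\sT_n=\sH^1_n+\tilde\Gamma_{[\nu,1]}$. Then
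\[
\sH_n=\sT_n-\tilde J\cdot Y+c,\qquad c=\tfrac\nu2h^2+E_1-E_\nu=O(1).
\]
By~\eqref{eq:pos2}, $\pm\tilde J\cdot Y\le\sH_n^1+\frac12|Y|^2$ and $\sH_n^1\le2\hat H_1(x(1))+|Y|^2$. Together with~\eqref{eq:comp}, this shows that $\sT_n+1$ and $\sH_n+1$ bound each other up to constants. So the $\sT_n$ define an operator $\sT$ on the same space $\cH$, with the same form domain as $\sH$.

Let $\tilde y(M)=M^{-1}\tilde w(\one_{[M,2M]})$, $M\ge1$. Inequality~\eqref{eq:pos1} with $t=\pm M^{1/2}Y$ gives
\[
\pm(\tilde y(M)-\tilde J)\cdot Y\le M^{-1/2}\big(\sH_n^1+\tfrac12|Y|^2\big).
\]
Take matrix elements between a sequence that is tame for $\sH_n$ and one that is tame for $\sT_n$. We see that $\sT$ differs from $\sH-c+\tilde y(M)\cdot Y$ by a form of relative norm $O(M^{-1/2})$. The product $\tilde y(M)\cdot Y$ acts on $\fock(\kf)$ alone. Letting $M\to\infty$, we conclude that
\[
\sT=\sT_\fock\otimes1+1\otimes\sH_\cK
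\]
for a self-adjoint operator $\sT_\fock$ on $\fock(\kf)$.

By (S2), $\sT$ has a simple ground state with gap at least $\min\{\frac14,\frac\nu2\}=\frac\nu2$. Hence the same holds for $\sT_\fock$ and $\sH_\cK$. Since $\Theta\ge\nu/2$, it also holds for $\sH$. Therefore, for almost all $n$, the spectral subspace of $\sH_n$ within distance $\nu/4$ of the bottom of the spectrum is one-dimensional.

\emph{Step 2: stability.} By~\eqref{eq:comp} and (S1),
\begin{equation}\label{eq:HJ}
\hat H_\nu(\xi)\ge\min_{x\in\R^2}\Big(\tfrac14(|x|-r)^2+\frac{\nu|x-\xi|^2}{2(1-\nu)}\Big)-2\ge\tfrac\nu3(|\xi|-r)^2-2 .
\end{equation}
So $h=r_\nu-r$ is bounded, and Step 1 gives (S2) at scale $\nu$. By~\eqref{eq:mean} and Lemma~\ref{lem:shear}, $r_\nu-r=\langle\Omega_\nu,\tilde J_1\Omega_\nu\rangle\to0$.

We claim that $\|(\sH_n+1)^{-1/2}\tilde J_1(\sH_n+1)^{-1/2}\|\to0$. The compression to energies at most $E$ tends to zero, by Lemma~\ref{lem:shear}. In the remaining blocks, replace $\tilde J_1$ by $\tilde y_1(M)$, which costs $CM^{-1/2}$ by~\eqref{eq:shift}. What is left is at most $C_ME^{-1/2}$. Letting $E\to\infty$ and then $M\to\infty$ proves the claim. Now Lemma~\ref{lem:stable}(b) and~\eqref{eq:HJ} give (S1) at scale $\nu$.

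\emph{Step 3: matrix elements at low energy.} We may assume that $[O_n]_1=1$. Subtract a constant so that the supremum in the definition of $[O_n]_1$, with $c=0$, is at most $2$. Let $c_0,c_1,c_2$ be given by Lemma~\ref{lem:liouville}, and denote the Fock space of that lemma by $\fock^1$.

Let $\mathcal G$ be the tensor product of $\fock^1$ with the ultraproduct of the spaces $\mathcal S$. It is a closed subspace of the ultraproduct of the spaces $\hfrak_\nu$, and it is invariant under the Weyl operators.

Let $h$ again be any bounded sequence. Let $\cK_<$ be the spectral subspace of $\sH_\cK$ within distance $\frac18$ of the bottom of its spectrum, and let $f_0$ be the ground state of $\sT_\fock$. For $\zeta\in\cK_<$, the vector $f_0\otimes\zeta$ has $\sT$-energy at most $\frac18$. By (S2), it is represented by a sequence of products whose first factor is the ground state of $\sH_n^1$. So it lies in $\mathcal G$. By irreducibility,
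\[
\fock(\kf)\otimes\cK_<\subset\mathcal G .
\]

Let $\Psi_n,\Psi_n'$ be $\frac32$-bounded sequences with classes $\Psi,\Psi'\in\fock(\kf)\otimes\cK_<$. The operator $\Sigma$ is a bounded continuous function of four commuting fields, whose distributions in $\Psi_n$ are tight. So $\Sigma\Psi_n$ can be approximated, uniformly in $n$, by linear combinations of Weyl operators applied to $\Psi_n$. Its class therefore lies in $\mathcal G$, and the same holds for $\Sigma\Psi_n'$.

By Lemma~\ref{lem:shear}, the limit of $\langle\Sigma\Psi_n',O_n(r\ev)\Sigma\Psi_n\rangle$ is the value of $X\otimes1$ on these two classes. Conjugation with $\Sigma$ turns $\tilde w_1(\one_{[1,M]})$ into $\nu h+\tilde w_1(\one_{[\nu,M]})$ and leaves $\Phi_2^M$ unchanged. So~\eqref{eq:shear} and Lemma~\ref{lem:liouville} give
\begin{equation}\label{eq:lift}
\lim_n\langle\Psi_n',O_n(x(1))\Psi_n\rangle=\big\langle\Psi',\big(c_0+c_1(\nu\lim h+\Phi_1)+c_2\Phi_2\big)\Psi\big\rangle,
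\end{equation}
where $\Phi_1,\Phi_2$ are now the forms at scale $\nu$.

\emph{Step 4: the estimates.} Take $h=r_\nu-r$. The two vectors in~\eqref{eq:slope} at scale $\nu$ are $\frac32$-bounded, and their classes lie in $\fock(\kf)\otimes\cK_<$. The first field component is free in the limit. So for the function $g$ in~\eqref{eq:slope}, and with $\Omega$ the ground state of $\sH$,
\[
2\Re\langle\sH^{-1}\tilde w_1(g)\Omega,\Phi_1\Omega\rangle=\int g=1,
\]
while constants and $\Phi_2$ contribute nothing. Hence $\beta_\nu(O_n)\to c_1$. The same computation at scale $1$ gives $\beta_1(O_n)\to c_1$. This proves~\eqref{eq:step2}.

To estimate $[O_n]_\nu$ it suffices to consider $\xi=(r+h)\ev$, by rotation invariance. Let $\Pi$ be the spectral projection of $\hat H_\nu(\xi)$ on $[0,\frac18]$, and decompose $G_\nu(\xi)^{-q}(O_n-c_0)G_\nu(\xi)^{-q}$ into four blocks. By Lemma~\ref{lem:reg}(b), the three blocks containing $1-\Pi$ have norm at most $C\nu^q$, with $C$ absolute.

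If $\Pi\ne0$, then $h$ is bounded by~\eqref{eq:HJ}. Choose $h$ and unit vectors that almost maximize the fourth block. Apply~\eqref{eq:lift} and Lemma~\ref{lem:boundary}, and use $G_\nu(\xi)\ge1+h^2/4-o(1)$ from Step 2. We obtain
\[
\lim_n\,[O_n]_\nu\le C\nu(|c_1|+|c_2|)+C\nu^q
\]
with $C$ absolute. Since $|c_j|\le C$, $c_1=\lim\beta_\nu(O_n)$, and $c_2=0$ in the even case, \eqref{eq:step1} and~\eqref{eq:step3} hold for almost all $n$ if $C_*$ is large enough.
\end{proof}

\subsection{Iteration}\label{sec:iter}

Fix $L=(4C_*)^4$ and $\eta=1/(8C_*)$. Let $\kappa$ be given by Proposition~\ref{prop:step}, and fix an integer $d$ with $L^d\ge\kappa$. Constants may now depend on these numbers. Put $\bar\mu=\kappa$. For $\mu_0\ge\bar\mu$ define
\[
\mu_i=L^i\mu_0\quad(0\le i\le\tau),\qquad\text{where }\Lambda/(2L)<\mu_\tau\le\Lambda/2 .
\]
From now on $r_i$ stands for $r_{\mu_i}$.

\begin{proposition}\label{prop:all}
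For every sufficiently large integer $d'$ there is $\bar\rho$ such that the following holds whenever $\tau\ge d'$ and $r_0\ge\bar\rho$. All $\mu_i$ are stable, $r_i\ge r_0-3$, and $|r_{i+1}-r_i|\le1$. Proposition~\ref{prop:step} applies to $\mu=\mu_i$ for $1\le i\le\tau-d$. Moreover, with $C$ independent of $d'$,
\begin{equation}\label{eq:defect}
\delta_{\mu_i}\le C\big(2^{-s}+L^{2s}/r_i\big)\qquad\text{for all integers }d\le s\le\tau-i .
\end{equation}
\end{proposition}

\begin{proof}
Since $\lambda\ge r_0\ge\bar\rho$, Lemma~\ref{lem:base} shows, for large $\bar\rho$, that the scales with $i\ge\tau-d'$ are stable, with $|r_i-\lambda|\le\frac12$ and defect at most $1/\kappa$.

We proceed by downward induction. Suppose that $\mu_l$ is stable for $l\ge i$, and that Proposition~\ref{prop:step} applies for $i<l\le\tau-d$. By Lemma~\ref{lem:stable}(a), $r_l\ge r_0-3$ for $l\ge i$. It suffices to prove~\eqref{eq:defect} at $i$. Indeed, for $i<\tau-d'$ the choice $s=d'$ then gives $\delta_{\mu_i}\le1/\kappa$, if first $d'$ and then $\bar\rho$ are large. Proposition~\ref{prop:step} then continues the induction.

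Let $M=\mu_{i+s}$. Write $|x(M)|^2$ and $Q_M$ as telescoping sums over $i+s\le l\le\tau$. For $l<\tau$ and $I=[\mu_l,\mu_{l+1}]$, the $l$-th terms are the following elements of $\cA_{\mu_l}$:
\[
|\xi|^2-|x(\mu_{l+1})|^2,\qquad Q_I=\xi\wedge p(\one_I)+\tilde Q_I .
\]
For $l=\tau$ they are $|\xi|^2$ and $Q_{\mu_\tau}$. By (S1), \eqref{eq:comp} and~\eqref{eq:base1}, each term $O_l$ satisfies $[O_l]_{\mu_l}\le Cr_l$. We pass from $\mu_l$ to $\mu_{l-d}$ by Lemma~\ref{lem:reg}(b). Each further step gains a factor $\frac14$, by~\eqref{eq:step1}. Hence
\begin{equation}\label{eq:tele}
[\,|x(M)|^2]_{\mu_i}+[Q_M]_{\mu_i}\le C\sum_{l\ge i+s}4^{i-l}(r_i+l-i)\le C2^{-s}r_i .
\end{equation}

Normalize $\mu_i=1$, so that $M=L^s$. Put $r=r_i$, $\xi=r\ev$, $G=G_1(r\ev)$ and $x=x(M)$. Then
\begin{align*}
J_1-r&=\frac{|x|^2-r^2}{2r}-\frac{|x-r\ev|^2}{2r}-(x_1-J_1),\\
\frac{Q_1}r-p_2(\chi\one_{[1,\infty)})&=\frac{Q_M}r+\frac{\tilde Q_{[1,M]}}r-p_2(\chi\one_{[M,\infty)}).
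\end{align*}
In each line, the first term is controlled by~\eqref{eq:tele}, up to an additive constant. The second lies between $\pm CM^2G/r$, by~\eqref{eq:comp}. The third lies between $\pm CM^{-1/2}G$, by~\eqref{eq:pos2} and~\eqref{eq:shift}.

Both left sides have mean zero in the ground state: the first by~\eqref{eq:mean}, the second because it is odd under $\sC$. This controls the additive constants, and~\eqref{eq:defect} follows.
\end{proof}

For even $O\in\cA_\Lambda$, put $N_i(O)=[O]_{\mu_i}/\mu_i$ and $\beta_i(O)=\beta_{\mu_i}(O)$. The next lemma says that $\partial_\lambda H$ changes the effective coupling, and that an observable which does not change it is irrelevant.

\begin{lemma}\label{lem:cone}
If $d'$ and $\bar\rho$ are large enough, then the following holds in the setting of Proposition~\ref{prop:all}, with $i_*=\tau-d'$.

\textup{(a)} For $O=\partial_\lambda H$ one has $\beta_0<0$, $|\beta_{i_*}|\ge\frac12$ and $N_{i_*}\le2C_*|\beta_{i_*}|$.

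\textup{(b)} If $O\in\cA_\Lambda$ is even and $\beta_0(O)=0$, then $4C_*|\beta_i|\le N_i\le3^{i-i_*}N_{i_*}$ for $0\le i\le i_*$.
\end{lemma}

\begin{proof}
For $1\le i\le\tau-d$, \eqref{eq:step2} and~\eqref{eq:step3} read
\begin{equation}\label{eq:rec}
|\beta_{i-1}-\beta_i|\le N_i/(8C_*),\qquad N_{i-1}\le C_*|\beta_{i-1}|+\tfrac14N_i .
\end{equation}
Suppose that $N_i<4C_*|\beta_i|$. Then $|\beta_{i-1}-\beta_i|<\frac12|\beta_i|$, and hence $N_{i-1}\le3C_*|\beta_{i-1}|$. So the condition $N_i<4C_*|\beta_i|$ propagates down to $i=0$, and the sign of $\beta_i$ is preserved.

(a) By~\eqref{eq:base2}, $N_{\tau-d}\le C$, and $|\beta_i+1|\le\frac1{10}$ for $i\ge i_*$. Iterating~\eqref{eq:rec} gives $N_{i_*}\le\frac32C_*+C4^{-d'}\le2C_*|\beta_{i_*}|$. Therefore $\beta_0<0$.

(b) Since $\beta_0=0$, the condition $N_i<4C_*|\beta_i|$ fails for every $i\le i_*$. Then~\eqref{eq:rec} gives $N_{i-1}\le\frac14N_{i-1}+\frac14N_i$.
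\end{proof}

We fix such a $d'$ from now on.

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
Fix $\chi$ with $\tau\ge d'$. The function $\lambda\mapsto r_0(\lambda)$ is upper semicontinuous and at most $\lambda$. It tends to infinity, by Lemma~\ref{lem:base} with $\kappa=\Lambda/\mu_0$.

Let $\mathcal E(s,\lambda)$ be the ground state energy of $H_{\mu_0}(s\ev)$, and consider a point where $r_0\ge\bar\rho$. There $\mu_0$ is stable. So $\mathcal E$ is analytic nearby, $r_0$ is its only minimizer in $s\ge0$, and $\partial_s^2\mathcal E\ge\mu_0/2$. Hence $r_0$ is analytic near this point, and by Lemma~\ref{lem:cone}(a)
\begin{equation}\label{eq:dr}
\partial_\lambda r_0=-\mu_0\,\beta_0(\partial_\lambda H)/\partial_s^2\mathcal E>0 .
\end{equation}
The closed nonempty set $\{\lambda:r_0\ge\rho\}$ is therefore a half-line on which $r_0$ increases strictly, and $r_0=\rho$ at its endpoint.
\end{proof}

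\section{Proof of norm resolvent convergence}\label{sec:conv}

In this section constants may depend on $\mu_0$ and $\rho$. Put $2\sigma=\log3/\log L\le\frac14$. We first compare two cut-offs $\chi_0,\chi_1$ of the same large size $\Lambda$. For $t\in[0,1]$ set
\[
\chi_t=(1-t)\chi_0+t\chi_1,\qquad\lambda_t=\lambda_{\chi_t},\qquad H_t=H(\lambda_t,\chi_t),\qquad\hat H_t=\hat H_{\chi_t}.
\]
By~\eqref{eq:dr} and the implicit function theorem, $\lambda_t$ is smooth. Proposition~\ref{prop:all} gives $\lambda_t\le\rho+\tau+1\le C\log\Lambda$. The ground state energy of $H_t$ is Lipschitz in $t$, so $V_t=\partial_t\hat H_t$ exists for almost every $t$.

\begin{lemma}\label{lem:V}
Let $P_E$ be the spectral projection of $\hat H_t$ on $[0,E]$. For almost every $t$ and all $E\ge1$,
\[
\|P_EV_tP_E\|\le C(\log\Lambda)^3E\,\min\big\{(E/\Lambda)^{2\sigma},(\Lambda/E)^{1/2}\big\}.
\]
\end{lemma}

\begin{proof}
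The observable $\dot H=\dot\lambda\,\partial_\lambda H+O$, with $O=-J\cdot w(\chi_1-\chi_0)$, is an even element of $\cA_\Lambda$. Since $r_0$ is constant along the path, the computation in~\eqref{eq:dr} gives $\beta_0(\dot H)=0$.

Consider the scale $\mu=\mu_{i_*}$, which is comparable to $\Lambda$. By~\eqref{eq:base1},
\begin{equation}\label{eq:crude}
\Lambda^2|\xi|^2+|w(g)|^2\le C\lambda^2\Lambda^2G_\mu(\xi)\qquad\text{for }|g|\le\one_{[\mu,2\Lambda]} .
\end{equation}
So $N_{i_*}(O)\le C\lambda^2$, and $|\beta_{i_*}(O)|\le C\lambda^2$ by Lemma~\ref{lem:stable}(c). Both parts of Lemma~\ref{lem:cone} now give
\[
|\dot\lambda|\,|\beta_{i_*}(\partial_\lambda H)|-C\lambda^2\le|\beta_{i_*}(\dot H)|\le\frac{N_{i_*}(\dot H)}{4C_*}\le\tfrac12|\dot\lambda|\,|\beta_{i_*}(\partial_\lambda H)|+C\lambda^2 .
\]
Thus $|\dot\lambda|\le C\lambda^2$, and~\eqref{eq:crude} yields $\dot H^2\le C\lambda^6\Lambda^2G_\mu(\xi)$. By~\eqref{eq:comp} with $\nu=0$, we get $\|P_E\dot HP_E\|\le C\lambda^3(\Lambda E)^{1/2}$ for $E\ge\mu$.

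For $E<\mu$, let $\mu_i$ be the smallest of our scales with $\mu_i\ge E$. By Lemmas~\ref{lem:reg}(b) and~\ref{lem:cone}(b),
\[
\inf_{c}\|P_E(\dot H-c)P_E\|\le C[\dot H]_{\mu_i}\le C\lambda^3E\,(E/\Lambda)^{2\sigma}.
\]
Finally, by the variational principle, the derivative of the ground state energy is the limit of $\langle\dot H\rangle$ along any minimizing sequence in $\ran P_1$. So in both cases we may replace the subtracted constant by this derivative, at the cost of a factor $2$.
\end{proof}

The operator $V_t$ is small between states of low energy, but not between low and high energies. The latter matrix elements are removed by the dressing.

\begin{lemma}[Dressing]\label{lem:dress}
Let $R_t=(\hat H_t+1)^{-1}$. There is a unitary $U$ on $\hfrak$, commuting with $Q$, such that for every Weyl operator $W$
\[
\|UR_1U^*-R_0\|\le C\Lambda^{-\sigma},\qquad\|UR_1WR_1U^*-R_0WR_0\|\le C_W\Lambda^{-\sigma}.
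\]
\end{lemma}

\begin{proof}
We omit $t$ where possible. For $l\ge0$ let $\Pi_l$ be the spectral projection of $\hat H+1$ on $[2^l,2^{l+1})$, and put
\[
\theta_l=(\log\Lambda)^3\min\{(2^l/\Lambda)^{2\sigma},(\Lambda/2^l)^{1/2}\}.
\]
Then $\sum_l\theta_l<\infty$ and $\sum_l2^{-l/2}\theta_l\le C\Lambda^{-\sigma}$. Define
\[
A_l=\int_0^\infty\e^{-s\hat H}\,\Pi_lV\Pi_{\le l-2}\,\e^{s\hat H}\,\di s,\qquad A=\sum_{l\ge2}(A_l-A_l^*).
\]
By Lemma~\ref{lem:V}, $\|A_l\|\le C\theta_l$. Moreover $[\hat H,A_l]=\Pi_lV\Pi_{\le l-2}$. Hence
\[
\dot R+[A,R]=-R\,(V-[\hat H,A])\,R=-\sum_{|l-l'|\le1}R\,\Pi_lV\Pi_{l'}R,
\]
and the norm of this operator is at most $C\sum_l2^{-l}\theta_l\le C\Lambda^{-\sigma}$.

By~\eqref{eq:shift},
\begin{equation}\label{eq:Wbound}
W^*(\hat H+1)W\le C_W(\hat H+1),
\end{equation}
and likewise for $W^*$. So $\|\Pi_lWR\|+\|RW\Pi_l\|\le C_W2^{-l/2}$. Together with $\|R\Pi_l\|\le2^{-l}$, this gives $\|R[A,W]R\|\le C_W\sum_l2^{-l/2}\theta_l\le C_W\Lambda^{-\sigma}$.

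The family $A_t$ is bounded, strongly measurable and skew-adjoint, and it commutes with $Q$. The Dyson series therefore yields unitaries $U_t$ with $\dot U_t=U_tA_t$ and $U_0=1$. By the bounds above, the derivatives of $U_tR_tU_t^*$ and of $U_tR_tWR_tU_t^*$ are $O(\Lambda^{-\sigma})$. Take $U=U_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The functions $\one_{[0,2^l]}$ and $\one_{[0,2^{l+1}]}$ are both cut-offs of size $2^l$. For every $\Lambda$, one of the functions $\one_{[0,2^l]}$ is a cut-off of size $\Lambda$. We compose the unitaries of Lemma~\ref{lem:dress} along the dyadic chain, and then make one more step to reach $\chi$. The errors are summable. We obtain unitaries $U'_\chi$ on $\hfrak$, commuting with $Q$, such that the operators
\[
R_\chi=U_\chi'(\hat H_\chi+1)^{-1}U_\chi'^*,\qquad W_\chi=U'_\chi WU_\chi'^*
\]
have two properties. First, $\|R_\chi-R_\infty\|\le C\Lambda^{-\sigma}$ for a fixed $R_\infty\ge0$ of norm $1$. Second, $R_\chi W_\chi R_\chi$ converges in norm.

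Let $\hfrak_\infty$ be the closure of $\ran R_\infty$. On this space define $H_\infty=R_\infty^{-1}-1$, and let $Q_\infty$ be the restriction of $Q$.

For $\varepsilon>0$, \eqref{eq:Wbound} gives
\[
\|W_\chi R_\chi-(R_\chi+\varepsilon)^{-1}R_\chi W_\chi R_\chi\|=\|\varepsilon(R_\chi+\varepsilon)^{-1}W_\chi R_\chi\|\le C_W\varepsilon^{1/2}.
\]
So $W_\chi R_\chi$ converges in norm, and the limit has its range in $\hfrak_\infty$. Therefore $W_\chi$ converges strongly on $\hfrak_\infty$ to an operator $W_\infty$ that preserves $\hfrak_\infty$. The same holds for the adjoints, so the $W_\infty$ are unitary and satisfy the Weyl relations.

By (S1) and~\eqref{eq:comp} with $\nu=0$,
\begin{equation}\label{eq:tight}
(|x(\mu_i)|-r_i)^2\le8(\hat H_\chi+1).
\end{equation}
In the notation of Lemma~\ref{lem:comp}, $\dG(\omega\one_{[0,\mu_i]})=F+\frac{\mu_i}2|x(\mu_i)|^2$ with $F\le\hat H_\chi$. Since $r_i\le\rho+i$, every field obeys $\Phi^2\le C_\Phi(\hat H_\chi+1)$ uniformly in $\chi$. This bound passes to the limit. It shows that the representation is regular. It also shows that $H_\infty$ is unbounded, since the fields are.

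Finally, choose a unitary $Z_\Lambda:\hfrak\to\hfrak_\infty$ that is the identity on the spectral subspace $\{H_\infty\le\Lambda\}$. This is possible because the complement of that subspace is separable and infinite-dimensional in both spaces. Then $\|Z_\Lambda R_\infty Z_\Lambda^*-R_\infty\|\le2/\Lambda$, and $Z_\Lambda,Z_\Lambda^*\to1$ strongly on $\hfrak_\infty$. The unitaries $U_\chi=Z_\Lambda U_\chi'$ have the required properties.
\end{proof}

\section{Proof of asymptotic freedom and nontriviality}\label{sec:AF}

We work in the setting of Proposition~\ref{prop:all}. The differences $r_{i+1}-r_i$ vanish in the Gaussian limit, so we follow a quantity close to $r_i^2$ instead. Put
\[
g_i=\mu_i^{-1}\one_{[\mu_i,2\mu_i]},\qquad y_i=w(g_i),\qquad m_i=\langle\Omega_{\mu_0},|y_i|^2\Omega_{\mu_0}\rangle .
\]
By~\eqref{eq:comp} and~\eqref{eq:bessel}, $|y_i-\xi|^2\le CG_{\mu_i}(\xi)$. With (S1) and~\eqref{eq:comp}, this gives
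\begin{equation}\label{eq:mr}
|\sqrt{m_i}-r_i|\le C .
\end{equation}

\begin{lemma}[One-loop flow]\label{lem:flow}
For every $\varepsilon>0$ there is $R$, independent of $\mu_0,\lambda,\chi$, such that
\[
\Big|m_{i+1}-m_i-\frac2{\pi^2}\log L\Big|\le\varepsilon\qquad\text{whenever }\ i,\ \tau-i,\ r_i\ge R .
\]
\end{lemma}

\begin{proof}
Since $\int(g_{i+1}-g_i)=0$, \eqref{eq:heis} gives, for any scale $\mu\le\mu_i$,
\[
\ii\big[H_\mu(\xi),(y_{i+1}+y_i)\cdot p(g_{i+1}-g_i)\big]=O_i-|y_{i+1}|^2+|y_i|^2,
\]
where $O_i=p(\omega^2(g_{i+1}+g_i))\cdot p(g_{i+1}-g_i)$. So $|y_{i+1}|^2-|y_i|^2$ and $O_i$ have the same expectation in every eigenstate.

Now $O_i\in\cA_{\mu_i}$ and $[O_i]_{\mu_i}\le C$, with no factor $r_i$. By~\eqref{eq:step1}, $[O_i]_{\mu_{i-s}}\le C4^{-s}$ for $d\le s\le i$. By Lemma~\ref{lem:reg}(b), the expectations of $O_i$ in $\Omega_{\mu_0}$ and in $\Omega_{\mu_{i-s}}$ differ by at most $C4^{-s}$. Hence
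\begin{equation}\label{eq:incr}
\big|m_{i+1}-m_i-\langle\Omega_{\mu_{i-s}},(|y_{i+1}|^2-|y_i|^2)\Omega_{\mu_{i-s}}\rangle\big|\le C4^{-s}.
\end{equation}

Take any sequence with $i,\tau-i,r_i\to\infty$, and fix $s$. By~\eqref{eq:defect}, the scales $\mu_{i-s}$ satisfy~\eqref{eq:seq}. The vectors $y_i$ and $y_{i+1}$ have the same mean, by~\eqref{eq:mean}. So Lemma~\ref{lem:fock} with $\nu=1$ shows that the expectation in~\eqref{eq:incr} tends to $v(L^{s+1})-v(L^s)$. Here, with $g=M^{-1}\one_{[M,2M]}$ and $\phi=k^2(g,g)$,
\[
v(M)=\tfrac12\langle\phi,\Theta^{-1}\phi\rangle_\kf=\frac1\pi\int_0^\infty\langle\phi,(\Theta^2+t^2)^{-1}\phi\rangle_\kf\,\di t .
\]
The vector $(\Theta^2+t^2)^{-1}\phi$ equals $k^2(k^2+t^2)^{-1}(g,g+c)$, where the constant $c$ is fixed by~\eqref{eq:bc}:
\[
(1+t\arctan t)\,c=\vartheta(t/M),\qquad\vartheta(t)=\int_1^2\frac{k^2\,\di k}{k^2+t^2}.
\]
Therefore, as $M\to\infty$,
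\[
v(M)=\frac32+\frac1\pi\int_0^\infty\frac{\vartheta(t/M)^2}{1+t\arctan t}\,\di t=\frac2{\pi^2}\log M+\text{const}+o(1).
\]
Letting $s\to\infty$ in~\eqref{eq:incr} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AF}]
Let $R$ be given by Lemma~\ref{lem:flow} for $\varepsilon=\pi^{-2}\log L$. Enlarge $\bar\rho$ so that $\bar\rho\ge R+3$. Then $r_i\ge R$ for all $i$, and $m_i$ grows at least linearly for $R\le i\le\tau-R$. By~\eqref{eq:mr} and $|r_{i+1}-r_i|\le1$, we get $r_i\to\infty$ as $i\to\infty$, uniformly over the cut-offs with $\tau\ge i$.

We may now apply Lemma~\ref{lem:flow} with arbitrary $\varepsilon$ to all but a bounded number of initial and final indices. Summing, and using~\eqref{eq:mr} and $|r_{i+1}-r_i|\le1$ again, gives
\begin{equation}\label{eq:law}
\frac{r_i^2}{\log\mu_i}\to\frac2{\pi^2}\qquad\text{as }i\to\infty,\text{ uniformly for }\tau\ge i .
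\end{equation}
Since $|\lambda_\chi-r_\tau|\le1$, this proves the first claim.

Let $M\in[\mu_i,\mu_{i+1})$ with $i<\tau$. Then $|x(M)-x(\mu_i)|^2\le C(\hat H_\chi+1)$, by two applications of~\eqref{eq:comp}. So~\eqref{eq:tight} gives $(|x(M)|-r_i)^2\le C(\hat H_\chi+1)$, with $C$ independent of $\rho$. Let $r(M)$ be an accumulation point of $r_i$ as $\Lambda\to\infty$. By Theorem~\ref{thm:conv}, bounded continuous functions of $x(M)$ converge strongly, so the inequality passes to the limit. Together with~\eqref{eq:law}, this proves~\eqref{eq:circle}.

By density, it follows that $|x(M)|^2/\log M\to2/\pi^2$ in probability in every vector state of $\hfrak_\infty$. In a van Hove representation, \eqref{eq:bessel} gives $|x(M)-c|^2\le C(\dG(\omega)+1)$ for $M\ge\mu_0$. So the distributions of $x(M)$ are tight in every vector state of such a representation, and also of any direct sum or direct integral of them. The two representations therefore have no nonzero equivalent subrepresentations.

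In an eigenvector of $Q_\infty$, the distribution of $x(M)$ is rotation invariant. Hence $x(M)/\sqrt{\log M}$ converges in distribution to the uniform measure on the circle of radius $\sqrt2/\pi$. This measure is not a limit of Gaussian measures, so the state is not quasi-free.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALLV} B. Alvarez, S. Lill, D. Lonigro and J. Valent\'in Mart\'in, ``Renormalization of generalized spin--boson models with critical ultraviolet divergences'', arXiv:2508.00803 (2025).
\bibitem{AES} V. Ambegaokar, U. Eckern and G. Sch\"on, ``Quantum dynamics of tunneling between superconductors'', Phys. Rev. Lett. \textbf{48} (1982), 1745.
\bibitem{AH} A. Arai and M. Hirokawa, ``On the existence and uniqueness of ground states of a generalized spin-boson model'', J. Funct. Anal. \textbf{151} (1997), 455.
\bibitem{CN} A. H. Castro Neto, E. Novais, L. Borda, G. Zar\'and and I. Affleck, ``Quantum magnetic impurities in magnetically ordered systems'', Phys. Rev. Lett. \textbf{91} (2003), 096401.
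\bibitem{DM} T. N. Dam and J. S. M{\o}ller, ``Asymptotics in spin-boson type models'', Commun. Math. Phys. \textbf{374} (2020), 1389.
\bibitem{FHV} M. Falconi, B. Hinrichs and J. Valent\'in Mart\'in, ``Wave function renormalization for particle-field interactions'', arXiv:2603.07045 (2026).
\bibitem{FH} K. Fredenhagen and J. Hertel, ``Local algebras of observables and pointlike localized fields'', Commun. Math. Phys. \textbf{80} (1981), 555.
\bibitem{Fro} J. Fr\"ohlich, ``On the infrared problem in a model of scalar electrons and massless, scalar bosons'', Ann. Inst. H. Poincar\'e A \textbf{19} (1973), 1.
\bibitem{GW} S. D. G{\l}azek and K. G. Wilson, ``Renormalization of Hamiltonians'', Phys. Rev. D \textbf{48} (1993), 5863.
\bibitem{HLV} B. Hinrichs, J. Lampart and J. Valent\'in Mart\'in, ``Ultraviolet renormalization of spin boson models I. Normal and 2-nilpotent interactions'', arXiv:2502.04876 (2025).
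\bibitem{Kos} J. M. Kosterlitz, ``Phase transitions in long-range ferromagnetic chains'', Phys. Rev. Lett. \textbf{37} (1976), 1577.
\bibitem{Lon} D. Lonigro, ``Generalized spin-boson models with non-normalizable form factors'', J. Math. Phys. \textbf{63} (2022), 072105.
\bibitem{LZ} S. L. Lukyanov and A. B. Zamolodchikov, ``Integrable circular brane model and Coulomb charging at large conduction'', arXiv:hep-th/0306188 (2003).
\bibitem{NNS} P. T. Nam, M. Napi\'orkowski and J. P. Solovej, ``Diagonalization of bosonic quadratic Hamiltonians by Bogoliubov transformations'', J. Funct. Anal. \textbf{270} (2016), 4340.
\bibitem{NS} H. Nickle and R. Serber, ``Charged-scalar strong-coupling theory'', Phys. Rev. \textbf{119} (1960), 449.
\bibitem{Piz} A. Pizzo, ``One-particle (improper) states in Nelson's massless model'', Ann. Henri Poincar\'e \textbf{4} (2003), 439.
\bibitem{Sim} L. Simon, ``Schauder estimates by scaling'', Calc. Var. Partial Differential Equations \textbf{5} (1997), 391.
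\bibitem{Wen} G. Wentzel, ``Zum Problem des statischen Mesonfeldes'', Helv. Phys. Acta \textbf{13} (1940), 269.
\bibitem{W65} K. G. Wilson, ``Model Hamiltonians for local quantum field theory'', Phys. Rev. \textbf{140} (1965), B445.
\bibitem{W70} K. G. Wilson, ``Model of coupling-constant renormalization'', Phys. Rev. D \textbf{2} (1970), 1438.
\end{thebibliography}

\end{document}
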